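\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\numberwithin{equation}{section}
\def\p{\partial}
\def\R{\mathbb R}
\def\D{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}

\title{The affine mean curvature flow\\ of convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove long time existence and convergence for the gradient flow of the affine area of closed convex surfaces in $\R^3$, a fourth order parabolic equation of Monge-Amp\`ere type. Every smooth, uniformly convex surface evolves smoothly for all time and, after rescaling, converges to an ellipsoid. No smallness or symmetry is assumed, and the flow can also be started from an arbitrary convex body. The proof rests on a monotonicity formula for the total Pick invariant, which leads to a priori estimates depending only on the initial volume.
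\end{abstract}

\maketitle

\section{Introduction}

The affine mean curvature equation and Abreu's equation \cite{Ab} belong to the family of fourth order equations
\begin{equation}\label{ell}
U^{ij}w_{ij}=f,\qquad w=[\det D^2u]^{\theta-1},
\end{equation}
where $u$ is a convex function of $n$ variables and $(U^{ij})$ is the cofactor matrix of its Hessian. They correspond to $\theta=\frac1{n+2}$ and $\theta=0$. Up to a constant factor, the left hand side is the first variation of
$$A_\theta(u)=\int[\det D^2u]^\theta dx,\qquad\text{respectively}\qquad A_0(u)=\int\log\det D^2u\,dx .$$
In dimension two, the interior regularity of maximizers for the first boundary value problem was proved by Trudinger and Wang \cite{TW2} in the affine case, and by Zhou \cite{Z} for Abreu's equation.

Here we study the gradient flow. For $\theta=0$ the equation $u_t=U^{ij}w_{ij}$ is the Calabi flow of torus invariant K\"ahler metrics. Its affine counterpart for $n=2$ is
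\begin{equation}\label{graph}
u_t=\tfrac16[\det D^2u]^{\frac14}\,U^{ij}w_{ij},\qquad w=[\det D^2u]^{-\frac34}.
\end{equation}
This equation is invariant under volume preserving affine maps of $\R^3$, so it can be posed for closed surfaces. By an {\it ovaloid} we mean a smooth closed convex surface in $\R^3$ with positive Gauss curvature. Let $\xi$ be its inward affine normal and $H$ its affine mean curvature, so that $H=1$ on the unit sphere. The problem is to find a family of ovaloids $M_t=X(M,t)$, where $M=S^2$, such that
\begin{equation}\label{flow}
\frac{\p X}{\p t}=-H\xi,\qquad X(\cdot,0)=X_0 .
\end{equation}
We call \eqref{flow} the {\it affine mean curvature flow}. It moves the surface in the direction of steepest increase of the affine area, and it reduces to \eqref{graph} for a graph.

We prove the following theorems.

\begin{theo}\label{main}
For every ovaloid $X_0:M\to\R^3$, problem \eqref{flow} has a unique smooth solution by ovaloids, defined for all $t\ge0$. As $t\to\infty$, the embeddings $(3t)^{-1/3}X(\cdot,t)$ converge in $C^\infty$ to an embedding whose image is an ellipsoid of volume $4\pi/3$ centred at the origin.
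\end{theo}

The initial surface need not be smooth or strictly convex. It may, for instance, be a polyhedron.

\begin{theo}\label{rough}
Let $K_0\subset\R^3$ be a compact convex set of volume $V_0>0$. There is a smooth family of ovaloids $M_t=\p K_t$, $0<t<\infty$, moving by $X_t=-H\xi$, such that $K_t\to K_0$ in the Hausdorff distance as $t\to0$. Every such family converges as in Theorem \ref{main}, and its cubic form $C$ and affine shape operator $S$ satisfy
$$|C|^2+|S|\le c\,t^{-\frac12}e^{cV_0/t},$$
where $c$ is an absolute constant.
\end{theo}

The closest earlier result is due to Andrews \cite{An2}. He proved that the corresponding flow of a smooth closed convex plane curve exists for all time and approaches an expanding ellipse. Theorem \ref{main} is the extension of his theorem to surfaces, for which we know of no previous global result with general initial data. The second order flow $X_t=\xi$ is understood in all dimensions \cite{An1}, by arguments which rely on the maximum principle. Much is also known about the stationary equation $H=0$. See \cite{Ca2, TW1, TW2, TW3}, and the recent preprints \cite{O, SXX} on the Bernstein problem.

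A further reason to study \eqref{flow} is that few fourth order geometric flows in more than one variable are known to converge for all initial data. Examples are the Calabi flow on Riemann surfaces \cite{Ch} and the Calabi flow of invariant metrics on two dimensional complex tori \cite{FH}. For the Willmore flow, the convergence theorem of Kuwert and Sch\"atzle \cite{KS} assumes that the initial energy is small. In the case of \eqref{flow} there is no comparison principle, and it is not evident that uniform convexity is preserved.

The affine area is monotone along \eqref{flow}, but it is too weak to detect singularities. Our main observation, proved in Section 2, is that a scale invariant quantity is also monotone. Let $J$ be the Pick invariant, $d\mu$ the affine area element and $B$ the trace-free part of $S$. In the notation of Section 2,
\begin{equation}\label{mono}
\frac{d}{dt}\int_MJ\,d\mu=-\frac14\int_M\big(|\D B|^2+|\nabla H-C(B)|^2\big)\,d\mu .
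\end{equation}
The functional $\int J\,d\mu$ is the classical projective area, and its first variation is known \cite{Sa}. What is new in \eqref{mono} is that the variation in the direction of the flow has a sign.

In Section 3 we prove local estimates for solutions with bounded affine invariants. In Section 4 we bound these invariants by a blow-up argument, and obtain long time existence. The use of a scale invariant dissipation in such an argument is familiar from \cite{KS}. Here \eqref{mono} forces a blow-up to consist of affine spheres, the evolution of $H$ forces $H=0$, and Calabi's inequality for the Pick invariant \cite{Ca1} then shows that the blow-up is trivial. Section 5 contains the proof of convergence. In Section 6 we prove Theorem \ref{rough} by approximation. The standard identities used in the paper are derived in the Appendix.

Formula \eqref{mono} is special to surfaces, and we make no claim in higher dimensions. We also do not prove uniqueness for nonsmooth initial data.

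\section{A monotone functional}

In this section we prove \eqref{mono} and derive its consequences. Throughout, $c$ and $c_k$ denote positive constants which may change from line to line. They are absolute in Sections 2--4.

We first fix the notation; see \cite{LSZH}. Let $X:M\to\R^3$ be an ovaloid, $g$ its Blaschke metric, and $\nabla$, $\Delta$, $\kappa$ the Levi-Civita connection, Laplacian and Gauss curvature of $g$. Norms and traces are taken with $g$. The structure equations are
\begin{equation}\label{str}
\nabla_i\nabla_jX=C_{ij}^kX_k+g_{ij}\xi,\qquad \xi_i=-S_i^kX_k,
\end{equation}
and the area element of $g$ is $d\mu=|\det(X_1,X_2,\xi)|\,dx^1dx^2$. The tensor $C_{ijk}$ is symmetric and trace-free, and $S_{ij}$ is symmetric. Put
$$H=\tfrac12\tr S,\quad B=S-Hg,\quad J=\tfrac12|C|^2,\quad C(B)_k=C_{ijk}B^{ij}.$$
We have (see the Appendix)
\begin{gather}
\kappa=H+J,\qquad \dv C=-B,\qquad \dv B=\nabla H+C(B),\label{gc}\\
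|C(B)|^2=J|B|^2.\label{alg}
\end{gather}
Let $V$ be the enclosed volume, and write
$$A=\int_Md\mu,\qquad E=\int_MJ\,d\mu,\qquad \beta=\int_M|B|^2d\mu .$$
The Gauss-Bonnet theorem and Blaschke's affine isoperimetric inequality \cite{Bl} give
\begin{equation}\label{gb}
\int_MH\,d\mu=4\pi-E,\qquad A^2\le12\pi V .
\end{equation}

Next we parametrize the ovaloid by its outer unit normal $N\in S^2$. Let $\bar g$, $\bar\nabla$, $d\sigma$ refer to the round sphere, and set $W[a]=\bar\nabla^2a+a\bar g$ for a function $a$. The cofactor matrix of $W[a]$ is divergence free. If $h$ is the support function, $W=W[h]$ and $\phi=(\det W)^{-1/4}$, then
\begin{equation}\label{supp}
\begin{gathered}
X=\bar\nabla h+hN,\qquad \xi=-\bar\nabla\phi-\phi N,\qquad g=\phi^{-1}W,\\
S=W^{-1}W[\phi],\qquad d\mu=\phi\det W\,d\sigma=\phi^{-3}d\sigma .
\end{gathered}
\end{equation}
With $(W^{ij})=W^{-1}$ we get $\Delta v=\phi W^{ij}\bar\nabla_i\bar\nabla_jv+2W^{ij}\phi_iv_j$. Hence
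$$\tr\big(W^{-1}W[\phi v]\big)=\Delta v+2Hv=:Lv .$$
Up to reparametrization, \eqref{flow} is therefore the first of the equations
\begin{equation}\label{hflow}
h_t=\phi H,\qquad \phi_t=-\tfrac14\phi\,LH,
\end{equation}
and the second follows from it.

The equation for $h$ is quasilinear, with principal part $-\frac18\phi^2W^{ij}W^{kl}h_{ijkl}$. It is parabolic as long as $W>0$. By the local existence theorem for such equations on closed manifolds \cite{MM}, every smooth initial function with $W>0$ has a unique smooth solution with $W>0$ on a maximal interval $[0,T)$.

\begin{rem}\label{scal}
The flow and the quantities $g,C,S$ are invariant under affine maps of determinant $\pm1$. If $X$ is a solution and $\lambda>0$, then so is
$$\tilde X(\cdot,t)=\lambda^{\frac43}X(\cdot,t_0+\lambda^{-4}t).$$
We call it the rescaling by $\lambda$ at time $t_0$. It has $\tilde g=\lambda^2g$, and $|\nabla^kC|$, $|\nabla^kS|$ are multiplied by $\lambda^{-k-1}$, $\lambda^{-k-2}$. Both $E$ and $\int\beta^2dt$ are unchanged.
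\end{rem}

\begin{lem}\label{first}
Along the flow,
$$\frac{dV}{dt}=4\pi-E,\quad \frac{dA}{dt}=\frac32\int_MH^2d\mu,\quad
\frac{dE}{dt}=-\frac12\int_M\big(|\nabla H|^2-H|B|^2\big)d\mu .$$
\end{lem}

\begin{proof}
By \eqref{supp} and \eqref{hflow}, $V'=\int h_t\det W\,d\sigma=\int H\,d\mu$ and $A'=\frac34\int LH\,d\mu$. This proves the first two formulas.

Let $Q(a,b)$ be the symmetric bilinear expression with $Q(a,a)=\det W[a]$. Then $\int a_1Q(a_2,a_3)\,d\sigma$ is symmetric in its three arguments, being three times the mixed volume. By \eqref{supp},
$$Q(h,\phi)=H\det W,\qquad Q(\phi,\phi)=\det S\,\det W .$$
In particular $\int H\,d\mu=\int\phi\,Q(h,\phi)\,d\sigma$, and so
\begin{align*}
\frac d{dt}\int_MH\,d\mu&=2\int\phi_tQ(h,\phi)\,d\sigma+\int h_tQ(\phi,\phi)\,d\sigma\\
&=\int_M\big(-\tfrac12H\,LH+H\det S\big)d\mu .
\end{align*}
Since $\det S=H^2-\frac12|B|^2$, the terms in $H^3$ cancel. The last formula now follows from \eqref{gb}.
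\end{proof}

For a symmetric trace-free tensor $P$ of order $m$, let $\D P$ be the orthogonal projection of $\nabla P$ onto the symmetric trace-free tensors of order $m+1$. We need the following Bochner formulas.

\begin{lem}\label{boch}
If $m=2$ or $3$, then
\begin{gather}
\int_M|\dv P|^2d\mu=\int_M\big(|\D P|^2+m\kappa|P|^2\big)d\mu,\label{b1}\\
|\Delta P-m\kappa P|\le c\,|\nabla\dv P| .\label{b2}
\end{gather}
\end{lem}

\begin{proof}
Use an orthonormal frame which is parallel at the given point. The tensor $P$ is determined by the pair $(a,b)=(P_{1\dots11},P_{1\dots12})$, and $|P|^2=2^{m-1}(a^2+b^2)$. The tensors $\dv P$ and $\D P$ correspond to the pairs
$$(a_1+b_2,\ b_1-a_2)\qquad\text{and}\qquad\tfrac12(a_1-b_2,\ b_1+a_2).$$
It follows that $|\nabla P|^2=|\dv P|^2+|\D P|^2$.

Let $I$ denote a multi-index of length $m-1$. The numbers $\nabla_2P_{I1}-\nabla_1P_{I2}$ are, up to order and sign, the components of $\dv P$. Hence
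$$\nabla_kP_{Ij}\nabla_jP_{Ik}=|\nabla P|^2-|\dv P|^2=|\D P|^2 .$$
On the other hand, the Ricci identity gives
$$\nabla_k\nabla_jP_{Ik}=\nabla_j(\dv P)_I+m\kappa P_{Ij}.$$
Multiplying by $P_{Ij}$ and integrating by parts, we obtain \eqref{b1}. The left hand side of the Ricci identity differs from $\Delta P_{Ij}$ by $\nabla_k(\nabla_kP_{Ij}-\nabla_jP_{Ik})$, which is bounded by $c|\nabla\dv P|$. This proves \eqref{b2}.
\end{proof}

\begin{theo}\label{monot}
Formula \eqref{mono} holds along the flow. Moreover
\begin{equation}\label{diss}
\beta^2\le-4\,\frac{d}{dt}E^2,\qquad\text{so that}\qquad\int_0^T\beta^2dt\le4E(0)^2 .
\end{equation}
\end{theo}

\begin{proof}
By \eqref{gc}, \eqref{alg} and the parallelogram law,
$$|\dv B|^2+|\nabla H-C(B)|^2=2|\nabla H|^2+2J|B|^2 .$$
By \eqref{b1} and $\kappa=H+J$,
$$\int_M|\dv B|^2d\mu=\int_M\big(|\D B|^2+2H|B|^2+2J|B|^2\big)d\mu .$$
When these are combined the terms $2J|B|^2$ cancel exactly, leaving
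$$2\int_M\big(|\nabla H|^2-H|B|^2\big)d\mu=\int_M\big(|\D B|^2+|\nabla H-C(B)|^2\big)d\mu .$$
Thus \eqref{mono} follows from Lemma \ref{first}. Next, since $B=-\dv C$,
$$\beta=\int_M\langle C,\nabla B\rangle\,d\mu=\int_M\langle C,\D B\rangle\,d\mu .$$
Therefore $\beta^2\le2E\int|\D B|^2d\mu\le-8EE'$.
\end{proof}

The monotonicity of $E$ allows us to bound it at positive times in terms of $V_0=V(0)$ alone. Let $K_t$ be the convex body bounded by $M_t$.

\begin{lem}\label{vol}
For $0<t<T$ we have $V(t)\le V_0+4\pi t$, and
\begin{gather}
|K_t\setminus K_0|+|K_0\setminus K_t|\le\big(4\pi t\,V(t)\big)^{\frac12},\label{hold}\\
E(t)\le4\pi+(4\pi V_0/t)^{\frac12}.\label{ebd}
\end{gather}
\end{lem}

\begin{proof}
The bound for $V$ follows from Lemma \ref{first}. The left hand side of \eqref{hold} is at most the volume swept out by the surfaces, which is at most $\int_0^t\int_M|H|\,d\mu\,dt$. By Lemma \ref{first},
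$$\Big(\int_M|H|\,d\mu\Big)^2\le A\int_MH^2d\mu=\frac13\frac d{dt}A^2 .$$
The Cauchy-Schwarz inequality in time and \eqref{gb} give \eqref{hold}.

To prove \eqref{ebd} we may assume $E(t)>4\pi$. Since $E$ is nonincreasing, $V'\le4\pi-E(t)<0$ on $[0,t]$. By \eqref{hold},
$$t\,(E(t)-4\pi)\le V_0-V(t)\le(4\pi tV_0)^{\frac12}.\qedhere$$
\end{proof}

\section{Local estimates}

In this section we show that a bound for finitely many affine invariants controls all of them. In the parametrization \eqref{flow} we have (see the Appendix)
\begin{align}
\p_tX_i&=HS_i^kX_k-H_i\xi,\label{e1}\\
\p_t\xi&=-\tfrac14(LH)\xi+dX\big(\tfrac14\nabla LH+S\nabla H\big),\label{e2}\\
\p_tg_{ij}&=\tfrac14(LH)g_{ij}+HS_{ij}-\nabla_i\nabla_jH+C_{ij}^kH_k,\label{e3}\\
\p_tH&=-\tfrac18L^2H-\tfrac12\dv(S\nabla H)-\tfrac12H|S|^2 .\label{e4}
\end{align}
Define
$$\Lambda(t)=\max_M\ \max_{0\le k\le3}\Big\{|\nabla^kC|^{\frac1{k+1}},\ |\nabla^kS|^{\frac1{k+2}}\Big\}.$$
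It is continuous in $t$, and rescaling by $\lambda$ divides it by $\lambda$. A {\it frame} at $(p,t)$ is a $3\times3$ matrix $F=(dX(e_1),dX(e_2),\xi)$, where $e_1,e_2$ is a $g(t)$-orthonormal basis of $T_pM$. Every frame has determinant $\pm1$. We write $D_r$ for the disc of radius $r$ about the origin of $\R^2$.

\begin{lem}\label{loc}
There is an absolute constant $r>0$ with the following property. Let $X$ be a solution on $[-1,0]$ with $\Lambda\le2$, and let $F$ be a frame at $(p,0)$. Then near $p$ the surfaces $F^{-1}(M_t-X(p,0))$ are the graphs of a function $u$ on $D_r\times[-r^2/2,0]$ which satisfies
$$\tfrac12I\le D^2u\le2I,\qquad \|u\|_{C^k}\le c_k\quad\text{for all }k .$$
In particular $|\nabla^kC|+|\nabla^kS|\le c_k$ at $t=0$ for all $k$.
\end{lem}

\begin{proof}
By Remark \ref{scal} we may assume that $F=I$ and $X(p,0)=0$. If an orthonormal basis is parallel along a unit speed curve, then by \eqref{str} its frame satisfies $|F^{-1}F'|\le c$. The same bound holds, by \eqref{e1}--\eqref{e3}, if the basis is moved in time by $\p_te_i=-\frac12g^{-1}(\p_tg)e_i$, which keeps it orthonormal.

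Let $\Omega$ be the closed $g(0)$-ball of radius $4r$ about $p$. It follows that every point of $\Omega\times[-r^2,0]$ has a frame with $|F-I|\le cr$. On this set $|g(t)-g(0)|\le cr^2$, and also $|X(p,t)|\le cr^2$.

Now fix $r$ small. Then the vector $(0,0,1)$ points into $K_t$ along $X(\Omega,t)$. So $X(\Omega,t)$ lies in the lower boundary of $K_t$, which is a graph. Its projection to the plane changes $g(0)$-lengths by a factor $1+O(r)$. By lifting line segments issuing from the image of $p$, we see that the projection covers $D_{2r}$. We obtain a solution $u$ of \eqref{graph} on $D_{2r}\times[-r^2,0]$, with $u$ and $Du$ bounded.

In the graph coordinates $g_{ij}=\delta_{ij}+O(r)$, and
$$u_{ij}=\rho\,g_{ij},\qquad u_t=-\rho H,\qquad\text{where }\ \rho=[\det D^2u]^{\frac14}=(\det g)^{\frac12}.$$
This gives the bounds for $D^2u$. Let $\Gamma$ be the Christoffel symbols of $g$. The horizontal components of \eqref{str} read
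$$\Gamma_{ij}^k=-C_{ij}^k-g_{ij}\xi^k,\qquad \p_i\xi^k=-S_i^k\qquad(k=1,2).$$
Thus $\Gamma$ is bounded. Differentiating these relations three times and using $\Lambda\le2$, we bound successively the derivatives of $\Gamma$ up to order three. Hence $u(\cdot,t)$ is bounded in $C^6$ and $u_t(\cdot,t)$ is bounded in $C^3$. In particular $D^2u$ and $D^3u$ are uniformly Lipschitz in $(x,t)$.

Finally, \eqref{graph} has the form
$$u_t+\tfrac18\rho^2u^{ij}u^{kl}u_{ijkl}=b(D^2u,D^3u),$$
where $(u^{ij})=(D^2u)^{-1}$ and $b$ is smooth. This is a uniformly parabolic linear equation for $u$ whose coefficients and right hand side are Lipschitz. The interior Schauder estimates \cite{Fr}, applied to this equation and then repeatedly to its derivatives, bound all derivatives of $u$ on $D_r\times[-r^2/2,0]$.
\end{proof}

\begin{rem}\label{use}
We will use Lemma \ref{loc} in two further ways.

(i) It provides charts of a fixed size in which $g$ is uniformly positive and has bounded derivatives. So interpolation inequalities hold with uniform constants, and unit balls have area bounded below. In particular, a bound for $A$ gives a bound for the diameter of $(M,g)$.

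(ii) Suppose in addition that $X$ and the frames are bounded. Then the inverses of the frames are bounded too. The lemma bounds the Euclidean principal curvatures above and below, and bounds all derivatives of the second fundamental form. Hence it bounds $W^{-1}$ and all $C^k$ norms of $h$.
\end{rem}

\begin{lem}\label{small}
Let $X^j$ be solutions on $[-1,0]$ with $\Lambda\le2$. Assume that $\int_{-1}^{-\eta}\beta^2dt\to0$ as $j\to\infty$, for every $\eta\in(0,1)$. Then at $t=0$ the tensors $\nabla^kB$ and $\nabla^{k+1}H$ tend to zero uniformly, for all $k\ge0$.
\end{lem}

\begin{proof}
Choose any points $p_j\in M$. The functions $u^j$ given by Lemma \ref{loc} subconverge smoothly. By the assumption, the graph of the limit has $B=0$ for $t<0$, hence also for $t=0$. By \eqref{gc} it has $\nabla H=0$. Since the points $p_j$ were arbitrary, the convergence is uniform.
\end{proof}

\section{A priori estimates}

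We now estimate $\Lambda$. At a point where $J$ attains its maximum over $M$ we have $\langle C,\Delta C\rangle\le0$. So \eqref{b2} and \eqref{gc} give the following form of Calabi's inequality:
\begin{equation}\label{cal}
(H+J)\,|C|\le c\,|\nabla B|\qquad\text{at a maximum point of }J .
\end{equation}

\begin{lem}\label{key}
There are absolute constants $\tau\ge2$ and $\epsilon>0$ such that every solution on $[-\tau,0]$ with $\Lambda\le2$ and $\Lambda(0)=1$ satisfies
$$\int_{-\tau}^{-1/\tau}\beta^2dt\ge\epsilon .$$
\end{lem}

\begin{proof}
If not, there are solutions $X^j$ on $[-j,0]$ with $\Lambda\le2$, $\Lambda(0)=1$ and $\int_{-j}^{-1/j}\beta^2dt\to0$. Apply Lemma \ref{small} to their time translates. For every fixed $a$, the tensors $B$, $\nabla H$ and all their covariant derivatives tend to zero uniformly on $M\times[-a,0]$. On this set \eqref{e4} becomes
$$\p_tH=-\tfrac32H^3+o(1).$$

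Hence, for any points $p_j$, the functions $H(p_j,\cdot)$ subconverge to a solution of $y'=-\frac32y^3$ defined on all of $(-\infty,0]$. If $y(0)\ne0$, then $y(t)^{-2}=y(0)^{-2}+3t$, which is impossible for large negative $t$. So $y(0)=0$. This shows that $H(\cdot,0)\to0$ uniformly.

By \eqref{cal}, $C(\cdot,0)\to0$ uniformly. By Lemma \ref{loc} and interpolation, the derivatives of $C$ also tend to zero. Therefore $\Lambda(0)\to0$, a contradiction.
\end{proof}

\begin{theo}\label{apr}
Every solution on $[0,T)$ satisfies
\begin{equation}\label{est}
t\,\Lambda(t)^4\le c\,e^{cE(0)^2}\qquad\text{and}\qquad t\,\Lambda(t)^4\le c\,e^{cV_0/t},
\end{equation}
with an absolute constant $c$.
\end{theo}

\begin{proof}
Put $m_k=2\tau^{2k+1}$. Suppose that the continuous function $t\Lambda(t)^4$ attains the value $m_l$. For $0\le k\le l$ let $t_k$ be the first time at which it equals $m_k$, and let $\lambda_k=\Lambda(t_k)$. Then $\Lambda^4\le2\lambda_k^4$ on $[t_k/2,t_k]$.

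The rescaling by $\lambda_k$ at time $t_k$ turns this interval into $[-m_k/2,0]$, which contains $[-\tau,0]$. By Lemma \ref{key} and Remark \ref{scal},
$$\int_{I_k}\beta^2dt\ge\epsilon,\qquad I_k=\Big[t_k\Big(1-\frac{\tau}{m_k}\Big),\ t_k\Big(1-\frac1{\tau m_k}\Big)\Big].$$
Since $t_{k+1}>t_k$ and $\tau/m_{k+1}=1/(\tau m_k)$, the intervals $I_k$ are disjoint. By \eqref{diss}, $(l+1)\epsilon\le4E(0)^2$. This proves the first estimate.

For the second, apply the first to the solution starting at time $t/2$, and bound $E(t/2)$ by \eqref{ebd}.
\end{proof}

\begin{prop}\label{long}
The maximal existence time $T$ is infinite.
\end{prop}

\begin{proof}
Suppose $T<\infty$. By Theorem \ref{apr}, $\Lambda$ is bounded on $[0,T)$. Moving frames in time as in the proof of Lemma \ref{loc}, we find that they remain bounded. Then $X$ remains bounded, by \eqref{flow}.

After a fixed rescaling, Remark \ref{use}(ii) applies at all times near $T$. So $W^{-1}$ and all $C^k$ norms of $h$ are bounded. By \eqref{hflow}, $h(\cdot,t)$ converges smoothly as $t\to T$, and the limit has $W>0$. The solution can then be continued past $T$, a contradiction.
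\end{proof}

\section{Convergence}

In this section we finish the proof of Theorem \ref{main}. Constants may now depend on the initial surface. Set
$$\hat X=(3t)^{-\frac13}X,\qquad s=\tfrac13\log(3t).$$
Quantities associated with $\hat X$ carry a hat and are measured with $\hat g$. Thus $\hat g=(3t)^{-1/2}g$, $\hat H=(3t)^{1/2}H$ and $\hat\xi=(3t)^{1/6}\xi$.

\begin{lem}\label{decay}
There is $\delta>0$ such that, for all $k\ge0$ and large $s$,
$$|\nabla^k\hat C|+|\nabla^k(\hat S-\hat g)|\le c_ke^{-\delta s}.$$
\end{lem}

\begin{proof}
By \eqref{est}, $\Lambda(t)^4\le c/t$. Hence Lemma \ref{loc} applies to the rescaling at time $t$ by $(c'/t)^{1/4}$, where $c'$ is a large constant. At its final time this rescaling is a fixed multiple of $\hat X$. So all derivatives of $\hat C$ and $\hat S$ are bounded. By \eqref{gb} and Lemma \ref{vol}, the area $\hat A$ is at most a constant $A_1$ for $t\ge1$. By Remark \ref{use}(i), the diameter of $\hat g$ is bounded.

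Since $\int_0^\infty\beta^2dt<\infty$, Lemma \ref{small} shows that $\nabla\hat B\to0$ and $\nabla\hat H\to0$. In particular the oscillation of $\hat H$ tends to zero. At a maximum point of $\hat J$, the Gauss-Bonnet theorem therefore gives
$$\hat H+\hat J\ge\max_M\hat\kappa-o(1)\ge\frac{4\pi}{A_1}-o(1).$$
By \eqref{cal}, $\hat J\to0$ uniformly. Consequently $\hat\kappa\ge\hat H\ge2\pi/A_1$ on all of $M$ for large $t$.

Now apply \eqref{b1} to $P=C$. For large $t$ it gives
$$\beta\ge6\int_M\kappa J\,d\mu\ge c\,t^{-\frac12}E .$$
Together with \eqref{diss}, this yields $(E^2)'\le-cE^2/t$. So $E=\frac12\int|\hat C|^2d\hat\mu$ decays exponentially in $s$. By interpolation, $|\nabla^k\hat C|\le c_ke^{-\delta s}$ with $\delta$ independent of $k$. By \eqref{gc}, the same bounds hold for $\hat B$, $\nabla\hat H$ and their derivatives.

It remains to estimate $\hat H-1$. By \eqref{e4},
$$\p_s(\hat H-1)=-\tfrac32\hat H(1+\hat H)(\hat H-1)+O(e^{-\delta s}).$$
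As $\hat H\ge2\pi/A_1$, we obtain $\hat H-1=O(e^{-\delta s})$ after decreasing $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In view of Proposition \ref{long}, only the convergence remains to be proved. We may take $\delta<1$. The derivatives $\p_s\hat X_i$, $\p_s\hat\xi$, $\p_s\hat g$ are given by the right hand sides of \eqref{e1}--\eqref{e3} for $\hat X$, with the additional terms $-\hat X_i$, $\frac12\hat\xi$, $-\frac32\hat g$ respectively. Each of the resulting expressions vanishes when $\hat S=\hat g$.

By Lemma \ref{decay}, $|\nabla^k\p_s\hat g|\le c_ke^{-\delta s}$. So $\hat g$ converges smoothly to a metric $g_\infty$, which has curvature $1$. In local coordinates, the matrix $(\hat X_1,\hat X_2,\hat\xi)$ satisfies a linear ordinary differential equation in $s$ whose coefficients are $O(e^{-\delta s})$ in every $C^k$ norm. Hence it converges smoothly, at the same rate. Write $\lim\hat\xi=-X_\infty$. Since
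$$\p_s\hat X=-\hat X-\hat H\hat\xi=-(\hat X-X_\infty)+O(e^{-\delta s})$$
in every $C^k$ norm, $\hat X$ converges smoothly to $X_\infty$.

Passing to the limit in \eqref{str} gives $\nabla^2X_\infty=-g_\infty X_\infty$. Identify $(M,g_\infty)$ with the unit sphere. The components of $X_\infty$ are then first spherical harmonics, so $X_\infty$ is the restriction of a linear map of $\R^3$. This map has determinant $\pm1$, because the frames do. The theorem follows.
\end{proof}

\section{Approximation}

We now use the second estimate in \eqref{est} to start the flow from a general convex body.

\begin{proof}[Proof of Theorem \ref{rough}]
Choose convex bodies $K^j$, bounded by ovaloids, which converge to $K_0$. Let $K^j_t$ be their evolutions, given by Theorem \ref{main}. On the set of convex bodies with nonempty interior, the volume of the symmetric difference and the Hausdorff distance define the same topology \cite{SW}. So by Lemma \ref{vol} there are $t_0,R>0$ with the following property: for large $j$ and $0\le t\le t_0$, the body $K_t^j$ lies in $B_R(0)$ and contains a ball of radius $1/R$.

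Fix $a\in(0,t_0)$. In this paragraph, all bounds are uniform in $j$ and in $t\in[a,t_0]$. By \eqref{est}, Lemma \ref{loc} applies after a fixed rescaling. By \eqref{gb} and Remark \ref{use}(i), the diameter of $(M,g)$ is bounded. Let $F$ be any frame. Transporting it along geodesics, we see that $F^{-1}F_1$ is bounded for every other frame $F_1$ at the same time. Hence $F^{-1}K_t^j$ has bounded Euclidean diameter. As $K^j_t$ contains a ball of radius $1/R$, the matrix $F^{-1}$ is bounded. So is $F$, since $|\det F|=1$. By Remark \ref{use}(ii) and \eqref{hflow}, $W^{-1}$ and all space and time derivatives of the support functions are bounded.

A subsequence therefore converges to a smooth solution by ovaloids $\p K_t$ on $(0,t_0]$. It extends to $(0,\infty)$ by Theorem \ref{main}. Inequality \eqref{hold} passes to the limit, and shows that $K_t\to K_0$ as $t\to0$.

Finally, consider any family as in the statement, and regard it as starting at a time $a>0$. Theorem \ref{main} gives the convergence as $t\to\infty$. Theorem \ref{apr} gives
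$$(t-a)\Lambda(t)^4\le c\,e^{cV(a)/(t-a)}$$
with an absolute constant $c$. Letting $a\to0$, we obtain the required estimate.
\end{proof}

\section{Appendix: Structure equations and their variation}

We verify here the identities \eqref{gc}, \eqref{alg} and \eqref{e1}--\eqref{e4}. They are standard, but the proof of Theorem \ref{monot} depends on their exact constants.

\smallskip
\noindent{\it Algebraic identities.}
In an orthonormal frame write $C_{111}=-C_{122}=x$, $C_{112}=-C_{222}=y$, $B_{11}=-B_{22}=a$ and $B_{12}=b$. Then
$$J=2(x^2+y^2),\qquad |B|^2=2(a^2+b^2),\qquad C(B)=2(xa+yb,\ ya-xb).$$
This gives \eqref{alg}. In the same way $C_{ijm}C_{ikm}=Jg_{jk}$.

\smallskip
\noindent{\it Integrability conditions.}
The Ricci identity says
$$(\nabla_l\nabla_j-\nabla_j\nabla_l)X_i=\kappa(g_{il}X_j-g_{ij}X_l).$$
Substituting \eqref{str} and taking the coefficient of $X_k$, we get
\begin{multline*}
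\nabla_lC_{ijk}-\nabla_jC_{ilk}+C_{ijm}C_{mlk}-C_{ilm}C_{mjk}-g_{ij}S_{lk}+g_{il}S_{jk}\\
=\kappa(g_{il}g_{jk}-g_{ij}g_{lk}).
\end{multline*}
Contraction in $i,l$ gives $\dv C+Jg+S=\kappa g$. Its trace and its trace-free part are the first two identities in \eqref{gc}. Similarly, the symmetry of $\nabla_j\nabla_i\xi$ gives
$$\nabla_jS_{ik}+S_{im}C_{mjk}=\nabla_iS_{jk}+S_{jm}C_{mik}.$$
Contraction in $j,k$ gives $\dv S=2\nabla H+C(B)$, which is the third identity.

\smallskip
\noindent{\it Evolution equations.}
Equation \eqref{e1} is the derivative of \eqref{flow}. By \eqref{supp}, every function $v$ satisfies
$$\bar\nabla(\phi v)+\phi vN=-v\xi+dX(\nabla v).$$
So in the parametrization by the unit normal, \eqref{hflow} gives
$$X_t=-H\xi+dX(\nabla H),\qquad \xi_t=-\tfrac14(LH)\xi+\tfrac14dX(\nabla LH).$$
Composing with the diffeomorphisms generated by $-\nabla H$ produces \eqref{flow} and adds $dX(S\nabla H)$ to $\xi_t$. This proves \eqref{e2}.

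Next, differentiate the first equation of \eqref{str} in $t$ and take the coefficient of $\xi$. We obtain
$$-\nabla_i\nabla_jH+HS_{ij}=-C_{ij}^kH_k+\p_tg_{ij}-\tfrac14(LH)g_{ij},$$
which is \eqref{e3}. Lastly, differentiate the second equation of \eqref{str} in $t$ and take the trace of the tangential part. This gives
$$\tfrac12H\,LH+\dv\big(\tfrac14\nabla LH+S\nabla H\big)=-2\p_tH-H|S|^2,$$
which is \eqref{e4}.

\end{document}
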